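\documentclass[10pt,english,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[marginratio={1:1,1:1},totalwidth=400pt,totalheight=600pt]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Groups with isomorphic $\ell^1$-algebras]{Discrete groups with isomorphic $\ell^1$-algebras are virtually isomorphic}
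\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two discrete groups whose $\ell^1$-algebras are isomorphic as complex algebras are virtually isomorphic, and that they are isomorphic modulo their FC-centers.
Nothing is assumed about the norm of the isomorphism or about the involution.
For ICC groups every isomorphism is composed of a group isomorphism, a character and an inner automorphism.
In particular, ICC groups and torsion-free nilpotent groups are determined by their $\ell^1$-algebras.
The proof rests on an elementary concentration argument for bounded groups of invertible elements.
\end{abstract}

\maketitle

\section{Introduction}

Groups are discrete throughout, and they may be uncountable.
The product in $\ell^1(G)$ is convolution and $\norm{\cdot}$ denotes the $\ell^1$-norm.
We identify a group element with its point mass.
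So $gf$ and $fg$ are the left and right translates of $f\in\ell^1(G)$.
A character $\chi\colon G\to\T$ is extended to the multiplicative functional $\chi(f)=\sum_gf(g)\chi(g)$.
The trivial character gives the augmentation $\varepsilon$.
The elements with finitely many conjugates form the \emph{FC-center} $\FC(G)$, and $G$ is \emph{ICC} when this subgroup is trivial.

Omland \cite{Omland} recently showed that $\ell^1(G)$ is hermitian precisely when $G$ has no nontrivial ICC quotient.
So the Banach $*$-algebra $\ell^1(G)$ knows whether the largest ICC quotient of $G$ is trivial.
This belongs to an old question: how much of $G$ does its group algebra remember?
Wendel \cite{Wendel} proved that a contractive isomorphism of group algebras comes from a group isomorphism and a character.
Greenleaf \cite{Greenleaf} described all contractive homomorphisms.
Kalton and Wood \cite{KaltonWood} showed that an isomorphism of norm sufficiently close to $1$ still determines the group.
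Gardella and Thiel \cite{GardellaThiel} extended Wendel's theorem to algebras of convolution operators on $L^p$.
For abelian groups no restriction on the norm is needed, by the work of Beurling and Helson \cite{BeurlingHelson} and Cohen \cite{Cohen}.
To our knowledge the problem for nonabelian groups and isomorphisms of arbitrary norm has remained open.
We solve it for all discrete groups, up to a finite ambiguity.

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be discrete groups such that $\ell^1(G)$ and $\ell^1(H)$ are isomorphic as complex algebras.
\begin{itemize}
\item[(a)] The groups $G/\FC(G)$ and $H/\FC(H)$ are isomorphic.
\item[(b)] There are subgroups $G_0\le G$ and $H_0\le H$ of finite index and finite normal subgroups $M\lhd G_0$ and $N\lhd H_0$ such that $G_0/M\cong H_0/N$.
\item[(c)] If $[H,\FC(H)]$ is a torsion group, then \textup{(b)} holds with $G_0=G$ and $H_0=H$.
\end{itemize}
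\end{theorem}

Two groups related as in (b) are called \emph{virtually isomorphic}.
For ICC groups we can describe all isomorphisms.

\begin{theorem}\label{thm:icc}
Let $H$ be an ICC group, let $G$ be any discrete group, and let $\theta\colon\ell^1(G)\to\ell^1(H)$ be an isomorphism of complex algebras.
Then there are a group isomorphism $\alpha\colon G\to H$, a character $\chi$ of $G$ and an invertible $u\in\ell^1(H)$ such that
\[
\theta(g)=\chi(g)\,u\,\alpha(g)\,u^{-1}\qquad\text{for all }g\in G.
\]
\end{theorem}

The finite subgroups in Theorem~\ref{thm:main} cannot be avoided.
Indeed $\Gamma\times\Z/4$ and $\Gamma\times(\Z/2)^2$ have isomorphic $\ell^1$-algebras for every group $\Gamma$.
The $\ell^1$-norm is also essential.
The wreath products $(\Z/4)\wr\Z$ and $(\Z/2)^2\wr\Z$ are nonisomorphic ICC groups.
An isomorphism $\C[\Z/4]\cong\C^4\cong\C[(\Z/2)^2]$, applied in every coordinate, identifies their complex group rings, their $C^*$-algebras and their von Neumann algebras.
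By Theorem~\ref{thm:icc} their $\ell^1$-algebras are different.

The plan of the proof is as follows.
The elements $v_g=\theta(g)$ form a bounded group of invertible elements in $\ell^1(H)$.
If $\theta$ has the form in Theorem~\ref{thm:icc}, then $v_gu$ is a scalar multiple of a right translate of $u$.
So we look for vectors $\xi$ such that all $v_g\xi$ lie in one compact set after suitable right translations.
We call such vectors tight.
The unit is usually not tight.
As $g$ goes to infinity, $v_g$ may break into clusters that drift away from each other.

In \cite{Omland} the additivity of the norm on separated supports is used to make inverses blow up.
Here nothing can blow up, and we use the same additivity in the opposite direction.
It shows that the pieces of a vector that breaks up are strictly smaller than the vector itself, when measured in an invariant norm.
We therefore consider factorizations $1=\sum_j\xi_j\eta_j$ and minimize the sum of a high power of the invariant norms of their terms.
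In a minimizer no term can break up any further.
So all $\xi_j$ are tight.

The tight vectors then split $\ell^1(H)$ into blocks that are permuted by $G\times H$.
If $H$ is ICC, then the blocks are the lines $\C uh$ for a single element $u$.
In general the stabilizer of a suitable block gives a map $G\to H$ that is multiplicative up to a finite set of errors.
A winding number turns this map into a homomorphism.

Some of these ideas have close relatives.
The passage to clusters is a form of the concentration-compactness principle of Lions \cite{Lions}.
Each $v_g$ has a coefficient of size at least $1/\norm{\theta}$, because $v_gv_{g^{-1}}=1$.
This is an analogue of the height condition under which Ioana, Popa and Vaes \cite[Theorem~3.1]{IPV} conjugate two copies of an ICC group inside a group factor.
Their theorem suggested Theorem~\ref{thm:icc}, although our proof does not use von Neumann algebras.
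Maps that are multiplicative up to a finite set were analyzed by Fujiwara and Kapovich \cite{FK}, and the winding number argument is modeled on the abelian theorem of \cite{BeurlingHelson}.
The only substantial results that we quote are classical theorems of Johnson, B.~H.~Neumann and van Kampen.
They are stated where they are used.

In Section~\ref{sec:clusters} we construct the tight factorization of the unit.
The blocks are introduced in Section~\ref{sec:blocks}.
Theorem~\ref{thm:icc} and Theorem~\ref{thm:main}(a) are proved in Section~\ref{sec:icc}, and the rest of Theorem~\ref{thm:main} in Section~\ref{sec:winding}.
Section~\ref{sec:consequences} records some consequences.

\section{Clusters and tight factorizations}\label{sec:clusters}

In this section $g\mapsto v_g$ is any homomorphism from $G$ into the invertible elements of $\ell^1(H)$ such that $\norm{v_g}\le C$ for all $g$.

Let $X=\ell^1(H)\oplus\ell^1(H)$ with the norm $\norm{(\xi,\eta)}=\norm\xi+\norm\eta$.
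We let $G$ act on the left and $H$ on the right by
\[
g\cdot(\xi,\eta)=(v_g\xi,\eta v_g^{-1})
\qquad\text{and}\qquad
(\xi,\eta)h=(\xi h,h^{-1}\eta).
\]
These actions commute.
We view $x=(\xi,\eta)$ as the function $x(k)=(\xi(k),\eta(k^{-1}))$ from $H$ to $\C^2$.
Then $(xh)(k)=x(kh^{-1})$.
The norm
\[
\norm x_*=\sup_{g\in G}\norm{g\cdot x}
\]
is invariant under both actions and satisfies $\norm x\le\norm x_*\le C\norm x$.

Fix a free ultrafilter $\omega$ on $\N$.
In this section limits in $n$ are taken along $\omega$, and ``almost all'' refers to $\omega$.
Suppose that a bounded sequence $x^n$ in $X$ converges pointwise to $y$.
Then $g\cdot x^n$ converges pointwise to $g\cdot y$ for every $g$, because $v_g$ and $v_g^{-1}$ are summable.
By splitting $H$ into a large finite set and its complement we also get
\begin{equation}\label{eq:additive}
\lim\norm{x^n}=\norm y+\lim\norm{x^n-y}.
\end{equation}

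\begin{definition}\label{def:clusters}
For each $n$ let $(x^n_j)_{j\in\N}$ be a family in $X$, and suppose that $\sup_n\sum_j\norm{x^n_j}<\infty$.
A \emph{track} is a sequence $(j_n,h_n)$ in $\N\times H$.
Its \emph{limit} is the pointwise limit of $x^n_{j_n}h_n^{-1}$.
Two tracks $(j_n,h_n)$ and $(j_n',h_n')$ are \emph{parallel} if there is $k\in H$ such that $(j_n',h_n')=(j_n,kh_n)$ for almost all $n$.
From each class of parallel tracks with nonzero limits choose one track $(j_{i,n},h_{i,n})$.
The limits $y_i$ of the chosen tracks are the \emph{clusters} of the sequence.
\end{definition}

Explicitly we have $y_i(k)=\lim x^n_{j_{i,n}}(kh_{i,n})$.
We write $x^n_j=(\xi^n_j,\eta^n_j)$ and $y_i=(\xi_i,\eta_i)$.

\begin{lemma}\label{lem:limit}
The clusters have the following properties.
\begin{itemize}
\item[(i)] For every $g\in G$ we have $\sum_i\norm{g\cdot y_i}\le\lim\sum_j\norm{g\cdot x^n_j}$.
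In particular there are only countably many clusters.
\item[(ii)] If $\sum_j\xi^n_j\eta^n_j=1$ for all $n$, then $\sum_i\xi_i\eta_i=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Take finitely many different pairs $(i,k)$.
The corresponding points $(j_{i,n},kh_{i,n})$ are different for almost all $n$.
Moreover $(g\cdot y_i)(k)=\lim(g\cdot x^n_{j_{i,n}})(kh_{i,n})$.
This gives (i).

For (ii) fix $k\in H$ and $\delta>0$, and let $B=\sup_n\sum_j\norm{x^n_j}$.
We have
\[
\sum_j(\xi^n_j\eta^n_j)(k)=\sum_{j,h}\xi^n_j(kh)\,\eta^n_j(h^{-1}).
\]
Let $S_n$ be the set of pairs $(j,h)$ with $|\eta^n_j(h^{-1})|\ge\delta$.
It has at most $B/\delta$ elements, and the terms outside $S_n$ contribute at most $\delta B$.
For almost all $n$ the set $S_n$ is enumerated by a fixed finite collection of tracks.
These have nonzero limits.
So each of them agrees for almost all $n$ with $(j_{i,n},hh_{i,n})$ for some pair $(i,h)$.
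Let $S$ be the set of these pairs.
Then
\[
\lim\sum_{(j,h)\in S_n}\xi^n_j(kh)\,\eta^n_j(h^{-1})=\sum_{(i,h)\in S}\xi_i(kh)\,\eta_i(h^{-1}).
\]
Every pair with $|\eta_i(h^{-1})|>\delta$ lies in $S$.
By (i) the right hand side differs from $\sum_i(\xi_i\eta_i)(k)$ by at most $\delta B$.
Since $\delta$ is arbitrary, (ii) follows.
\end{proof}

Put $\gamma=(1+C^{-2})^{-1}$ and fix an integer $m\ge2$ with $\gamma^{m-1}\le1/(2C^2)$.
We measure a family $(x_j)$ by its \emph{cost} $\sum_j\norm{x_j}_*^m$.
The next lemma shows that breaking up always lowers the cost.

\begin{lemma}\label{lem:cost}
Let $(j_n)$ be a sequence in $\N$ and put $t=\lim\norm{x^n_{j_n}}_*$.
Let $I$ be the set of all $i$ such that $j_{i,n}=j_n$ for almost all $n$.
Then
\[
\sum_{i\in I}\norm{y_i}_*^m\le t^m.
\]
If $t>0$ and equality holds, then there are $h_n\in H$ such that $x^n_{j_n}h_n^{-1}$ converges in norm to a nonzero vector.
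\end{lemma}

\begin{proof}
We may assume that $I$ is nonempty.
Write $x^n=x^n_{j_n}$.
Let $y_1$ be a cluster with index in $I$ for which $\norm{y_1}_*$ is largest.
Put
\[
r^n=x^nh_{1,n}^{-1}-y_1\qquad\text{and}\qquad s=\lim\norm{r^n}_*.
\]
For each $g\in G$ we have $\norm{g\cdot r^n}\ge\norm{r^n}_*/C$.
So \eqref{eq:additive} gives
\[
t\ge\lim\norm{g\cdot x^n}=\norm{g\cdot y_1}+\lim\norm{g\cdot r^n}\ge\norm{g\cdot y_1}+s/C.
\]
Taking the supremum over $g$ we get
\begin{equation}\label{eq:strict}
\norm{y_1}_*+s/C\le t.
\end{equation}

Let $i\in I\setminus\{1\}$.
The tracks of $y_i$ and $y_1$ are not parallel, so $y_1h_{1,n}h_{i,n}^{-1}$ tends to zero pointwise.
Hence $y_i$ is also the limit of the sequence $r^nh_{1,n}$ along the track of $y_i$.
As in Lemma~\ref{lem:limit}(i) we get $\sum_{i\in I\setminus\{1\}}\norm{y_i}\le s$.
Therefore
\[
\sum_{i\in I\setminus\{1\}}\norm{y_i}_*\le Cs.
\]
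Each term of this sum is at most $\norm{y_1}_*$ and at most $Cs$.
By \eqref{eq:strict} it is then at most $\gamma t$.
It follows that
\[
\sum_{i\in I}\norm{y_i}_*^m
\le t^{m-1}\norm{y_1}_*+(\gamma t)^{m-1}Cs
\le t^{m-1}\Bigl(t-\frac sC+\frac s{2C}\Bigr)\le t^m.
\]
If $t>0$ and equality holds, then $s=0$.
\end{proof}

We sum this estimate over the sequences $(j_n)$, identifying those that agree for almost all $n$.
This gives
\begin{equation}\label{eq:cost}
\sum_i\norm{y_i}_*^m\le\lim\sum_j\norm{x^n_j}_*^m.
\end{equation}

\begin{lemma}\label{lem:tight}
There are countably many pairs $(\xi_j,\eta_j)\in X$ and maps $\kappa_j\colon G\to H$ such that
\[
\sum_j\xi_j\eta_j=1,\qquad\sum_j\bigl(\norm{\xi_j}+\norm{\eta_j}\bigr)\le2C,
\]
and such that for every $j$ the sets
\[
\{v_g\xi_j\kappa_j(g)^{-1}:g\in G\}\qquad\text{and}\qquad\{\kappa_j(g)\eta_jv_g^{-1}:g\in G\}
\]
are precompact in $\ell^1(H)$.
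\end{lemma}

\begin{proof}
Call a family $x_j=(\xi_j,\eta_j)$, $j\in\N$, \emph{admissible} if
\[
\sum_j\xi_j\eta_j=1\qquad\text{and}\qquad\sum_j\norm{g\cdot x_j}\le2C\quad\text{for all }g\in G.
\]
The family whose only nonzero term is $(1,1)$ is admissible.
If $(x_j)$ is admissible, then $(g\cdot x_j)$ is admissible and has the same cost.
By Lemma~\ref{lem:limit} the clusters of a sequence of admissible families form an admissible family, after adding zero terms if necessary.
Apply this to a sequence whose costs tend to the infimum.
By \eqref{eq:cost} we obtain an admissible family $(x_j)$ of minimal cost.

Let $(g_n)$ be any sequence in $G$ and consider the clusters of the families $(g_n\cdot x_j)_j$.
Since $\norm{x_j}_*\to0$, every cluster belongs to a sequence of indices that is constant for almost all $n$.
The cost cannot decrease.
So equality holds in Lemma~\ref{lem:cost} for each constant sequence $j_n=j$.
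Fix $j$ with $x_j\neq0$.
Then there are $h_n\in H$ such that a subsequence of $(g_n\cdot x_j)h_n^{-1}$ converges in norm to some $y\neq0$.

For $g\in G$ let $\kappa_j(g)$ be a point of $H$ where the function $g\cdot x_j$ is largest in norm.
Then $(g_n\cdot x_j)h_n^{-1}$ is largest at $\kappa_j(g_n)h_n^{-1}$.
Along our subsequence these points stay in a finite set, because $y\neq0$.
So $(g_n\cdot x_j)\kappa_j(g_n)^{-1}$ has a convergent subsequence.
The sequence $(g_n)$ was arbitrary, and hence $\{(g\cdot x_j)\kappa_j(g)^{-1}:g\in G\}$ is precompact.
We discard the terms with $x_j=0$.
\end{proof}

\section{Blocks}\label{sec:blocks}

We keep the homomorphism $v$ and fix $\xi_j$, $\eta_j$ and $\kappa_j$ as in Lemma~\ref{lem:tight}.
Note that $(\sum_j\norm{\xi_j})(\sum_j\norm{\eta_j})\le C^2$.
Note also that $\norm{v_g\zeta}\ge\norm\zeta/C$ for all $\zeta\in\ell^1(H)$.

The functions in a precompact subset of $\ell^1(H)$ are uniformly small outside a finite set.
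This has the following consequence.

\begin{lemma}\label{lem:proper}
Let $\Gamma$ be a group and let $K\subseteq\ell^1(\Gamma)$ be a compact set with $0\notin K$.
Then only finitely many $h\in\Gamma$ satisfy $Kh\cap K\neq\emptyset$ or $hK\cap K\neq\emptyset$.
\end{lemma}

\begin{proof}
There is $\delta>0$ such that every $f\in K$ takes a value of modulus at least $\delta$.
There is a finite set $F$ outside which $|f|<\delta$ for all $f\in K$.
So $h$ lies in $F^{-1}F$ or in $FF^{-1}$.
\end{proof}

\begin{definition}\label{def:block}
For a map $\kappa\colon G\to H$ let
\[
E_\kappa=\bigl\{\zeta\in\ell^1(H):\{v_g\zeta\kappa(g)^{-1}:g\in G\}\text{ is precompact}\bigr\}.
\]
The nonzero spaces $E_\kappa$ are called \emph{blocks}.
We write $\kappa'\sim\kappa$ if the set $\{\kappa'(g)\kappa(g)^{-1}:g\in G\}$ is finite.
\end{definition}

Each $E_\kappa$ is a closed subspace, since the $v_g$ are uniformly bounded.
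It depends only on the equivalence class of $\kappa$.
For $h\in H$ let $\kappa h$ be the map $g\mapsto\kappa(g)h$.
Then $E_\kappa h=E_{\kappa h}$.
Similarly $v_aE_\kappa=E_{\kappa'}$ with $\kappa'(g)=\kappa(ga)$.
So the representation
\[
\sigma(a,h)\zeta=v_a\zeta h^{-1}
\]
of $G\times H$ on $\ell^1(H)$ permutes the blocks.

\begin{lemma}\label{lem:decomposition}
The following hold.
\begin{itemize}
\item[(i)] If $\zeta\in E_\kappa$ and $(\eta_j\zeta)(h)\neq0$, then $\kappa_jh\sim\kappa$.
\item[(ii)] Inequivalent maps never define the same block.
\item[(iii)] Every $f\in\ell^1(H)$ has a unique absolutely convergent expansion $f=\sum_Ef_E$, where $E$ runs through the blocks and $f_E\in E$.
Moreover $\sum_E\norm{f_E}\le C^2\norm f$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta\in E_\kappa$.
The elements
\[
f_g=\bigl(\kappa_j(g)\eta_jv_g^{-1}\bigr)\bigl(v_g\zeta\kappa(g)^{-1}\bigr)=\kappa_j(g)\,\eta_j\zeta\,\kappa(g)^{-1}
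\]
form a precompact set.
The value of $f_g$ at $\kappa_j(g)h\kappa(g)^{-1}$ is $(\eta_j\zeta)(h)$.
If this number is nonzero, then these points lie in a finite set.
This proves (i).

Every $f\in\ell^1(H)$ satisfies
\[
f=\sum_j\xi_j\eta_jf=\sum_{j,h}(\eta_jf)(h)\,\xi_jh,
\]
and the norms of the terms on the right add up to at most $C^2\norm f$.
We have $\xi_jh\in E_{\kappa_jh}$.
Let $Q_\kappa f$ be the sum of the terms with $\kappa_jh\sim\kappa$.
Then $Q_\kappa$ is a bounded operator with values in $E_\kappa$.
By (i) it is the identity on $E_\kappa$, and it vanishes on $E_{\kappa'}$ when $\kappa'\not\sim\kappa$.
This gives (ii) and (iii).
\end{proof}

By (iii), a uniformly bounded family of functionals, one on each block, defines a bounded functional on $\ell^1(H)$.

So far $v$ has been an arbitrary bounded homomorphism.
From now on we let $\theta\colon\ell^1(G)\to\ell^1(H)$ be an isomorphism of complex algebras.
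Johnson's theorem \cite{Johnson} states that a homomorphism from a Banach algebra onto a semisimple Banach algebra is continuous.
Group algebras are semisimple, so $\theta$ and $\theta^{-1}$ are bounded.
The functional $\varepsilon\circ\theta$ is given by a character $\chi_0$ of $G$.
We compose $\theta$ with the automorphism $g\mapsto\overline{\chi_0(g)}g$ of $\ell^1(G)$ and thereby assume that
\[
\varepsilon\circ\theta=\varepsilon.
\]
We put $v_g=\theta(g)$ and $D=\FC(H)$.

\begin{lemma}\label{lem:index}
Let $L$ be a subgroup of $H$.
Suppose that $E_\kappa\neq\{0\}$ and that $\kappa(G)$ is contained in finitely many left cosets of $L$.
Then $L$ has finite index in $H$.
\end{lemma}

\begin{proof}
Choose $\zeta\in E_\kappa$ and $x\in H$ with $\zeta(x)\neq0$.
Choose $\delta>0$ with $\delta\norm{\theta^{-1}}<|\zeta(x)|$.
By precompactness there is a finite set $F\subseteq H$ such that every $v_g\zeta$ has mass at most $\delta$ outside $FL$.
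Each $k\in H$ can be written as $k=\sum_gc(g)v_g$ with $\norm c\le\norm{\theta^{-1}}$.
So $k\zeta$ has mass less than $|\zeta(x)|$ outside $FL$.
Hence $kx\in FL$.
Since $k$ is arbitrary, $H=FL$.
\end{proof}

\begin{lemma}\label{lem:functionals}
Let $E$ be a block.
\begin{itemize}
\item[(i)] We have $Eh=E$ if and only if $h\in D$.
\item[(ii)] Let $\chi$ be a character of $H$.
Let $\psi$ be a nonzero bounded functional on $E$ with $\psi(\zeta d)=\chi(d)\psi(\zeta)$ for all $\zeta\in E$ and $d\in D$.
Then $\psi$ is a multiple of $\chi|_E$, and $\chi$ vanishes on every block that is not of the form $Eh$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $E=E_\kappa$.
By Lemma~\ref{lem:decomposition}(ii) we have $Eh=E$ exactly when the set $\{\kappa(g)h\kappa(g)^{-1}:g\in G\}$ is finite.
This holds if $h\in D$.
Conversely, if the set is finite, then $\kappa(G)$ lies in finitely many left cosets of the centralizer of $h$.
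Then $h\in D$ by Lemma~\ref{lem:index}.

For (ii), extend $\psi$ to the block $Eh$ by $\psi(\zeta h)=\chi(h)\psi(\zeta)$.
This is well defined by (i).
Extend it by zero on all other blocks.
We get a nonzero bounded functional on $\ell^1(H)$ with $\psi(fh)=\chi(h)\psi(f)$ for all $f$ and $h$.
Such a functional equals $\psi(1)\chi$.
\end{proof}

\section{ICC groups and the FC-center}\label{sec:icc}

\begin{proof}[Proof of Theorem~\ref{thm:icc}]
We normalize $\theta$ as above.
This accounts for the character in the statement.
Since $D$ is trivial, Lemma~\ref{lem:functionals}(ii) applies to the trivial character and to every nonzero bounded functional on every block.
So each block is one-dimensional, $\varepsilon$ is nonzero on it, and all blocks are right translates of each other.
Choose $u$ in a block with $\varepsilon(u)=1$.
The blocks are then the lines $\C uh$, and they are different for different $h$.

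By Lemma~\ref{lem:decomposition}(iii) the map $f\mapsto uf$ is a bijection of $\ell^1(H)$.
So there is $u'$ with $uu'=1$.
From $u(u'u-1)=0$ we get $u'u=1$.
Thus $u$ is invertible.

For $g\in G$ the vector $v_gu$ lies in a block and has augmentation $1$.
Hence $v_gu=u\alpha(g)$ for a unique $\alpha(g)\in H$.
So the isomorphism $u^{-1}\theta(\cdot)u$ maps $g$ to $\alpha(g)$.
It follows that $\alpha$ is a bijective homomorphism.
\end{proof}

We return to arbitrary groups.
Fix a block $E=E_\kappa$ on which $\varepsilon$ is nonzero, and let
\[
\Lambda=\{(a,h)\in G\times H:v_aEh^{-1}=E\}
\]
be its stabilizer.

\begin{lemma}\label{lem:stabilizer}
The subgroup $\Lambda$ projects onto $G$ and onto $H$.
Moreover $(e,h)\in\Lambda$ if and only if $h\in\FC(H)$, and $(a,e)\in\Lambda$ if and only if $a\in\FC(G)$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of blocks on which $\varepsilon$ is nonzero.
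It is invariant under $G\times H$.
By Lemma~\ref{lem:functionals}(ii) it consists of the blocks $Eh$.
So $\Lambda$ projects onto $G$.

Let $\psi$ be the functional that agrees with $\varepsilon$ on the blocks $v_aE$ and vanishes on all other blocks.
Then $\psi(v_af)=\psi(f)$ for all $a\in G$ and $f\in\ell^1(H)$.
Since $\theta$ is onto and preserves $\varepsilon$, it follows that $\psi(f'f)=\varepsilon(f')\psi(f)$ for all $f',f\in\ell^1(H)$.
So $\psi$ is a nonzero multiple of $\varepsilon$.
Hence every block in $\mathcal B$ has the form $v_aE$, and $\Lambda$ projects onto $H$.

The assertion about $(e,h)$ is Lemma~\ref{lem:functionals}(i).
Let $a\in G$ and let $\zeta\in E$ be nonzero.
We have
\[
v_g(v_a\zeta)\kappa(g)^{-1}=v_{gag^{-1}}\bigl(v_g\zeta\kappa(g)^{-1}\bigr).
\]
If $a\in\FC(G)$, then the right hand side stays in a compact set.
So $v_a\zeta\in E$ and $v_aE=E$.
Conversely, suppose that $v_aE=E$.
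Then the left hand side and the vectors $v_g\zeta\kappa(g)^{-1}$ lie in a compact set that does not contain $0$.
We apply $\theta^{-1}$ and use Lemma~\ref{lem:proper} in $\ell^1(G)$.
It shows that the elements $gag^{-1}$ form a finite set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
By Lemma~\ref{lem:stabilizer} the image of $\Lambda$ in $G/\FC(G)\times H/\FC(H)$ is the graph of an isomorphism.
\end{proof}

\section{Winding numbers and the proof}\label{sec:winding}

We keep the block $E$ and its stabilizer $\Lambda$.
It remains to lift the isomorphism of Theorem~\ref{thm:main}(a) through the FC-centers.

We use the following theorem of B.~H.~Neumann \cite{Neumann}.
In a group all of whose conjugacy classes are finite, the elements of finite order form a subgroup that contains the commutator subgroup, and this subgroup is finite if the group is finitely generated.
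Let $T$ be the torsion subgroup of $D$.
Then $T$ is normal in $H$ and $D/T$ is torsion-free abelian.
A finite subset of $D$ generates a finitely generated normal subgroup of $H$.
So every finite subset of $T$ lies in a finite normal subgroup of $H$.

\begin{definition}\label{def:section}
Let $G_0$ be a subgroup of $G$.
A \emph{section} on $G_0$ is a map $\kappa\colon G_0\to H$ such that $(a,\kappa(a))\in\Lambda$ for all $a\in G_0$, and $\{v_a\zeta\kappa(a)^{-1}:a\in G_0\}$ is precompact for all $\zeta\in E$.
Its \emph{defect} is the set of all elements $\kappa(a)\kappa(b)\kappa(ab)^{-1}$ with $a,b\in G_0$.
\end{definition}

If $\kappa$ is a section and $a\mapsto d_a\in D$ takes finitely many values, then $a\mapsto d_a\kappa(a)$ is again a section.

\begin{lemma}\label{lem:sections}
The following hold.
\begin{itemize}
\item[(i)] There is a section on $G$.
\item[(ii)] The defect of a section is a finite subset of $D$.
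\item[(iii)] Let $\kappa$ be a section on a subgroup $G_0$ of finite index, and suppose that its defect lies in $T$.
Then there is a finite normal subgroup $N$ of $H$ such that $\kappa$ induces a homomorphism $G_0\to H/N$ with finite kernel and with image of finite index.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a nonzero $\zeta\in E$.

(i) Write $E=E_\kappa$.
The vector $v_a\zeta\kappa(a)^{-1}$ lies in the block $v_aE\kappa(a)^{-1}$.
These vectors form a precompact set and have norm at least $\norm\zeta/C$.
If $f$ and $f'$ lie in different blocks, then $\norm f\le C^2\norm{f-f'}$ by Lemma~\ref{lem:decomposition}(iii).
So only finitely many blocks occur.
By Lemma~\ref{lem:stabilizer} we can write $v_aE\kappa(a)^{-1}=Eh_a$, and we may choose $h_a$ from a finite set.
Then $a\mapsto h_a\kappa(a)$ is a section.

(ii) Put $\lambda_a=(a,\kappa(a))$ and $c=\kappa(a)\kappa(b)\kappa(ab)^{-1}$.
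Then $\lambda_a\lambda_b=(e,c)\lambda_{ab}$, and so $c\in D$.
The operators $\sigma(\lambda_a)$ are uniformly bounded and carry each vector of $E$ into a compact set.
Hence they carry each precompact subset of $E$ into a compact set.
So both $\sigma(\lambda_{ab})\zeta$ and
\[
\sigma(\lambda_a)\sigma(\lambda_b)\zeta=\bigl(\sigma(\lambda_{ab})\zeta\bigr)c^{-1}
\]
stay in a compact set that does not contain $0$.
By Lemma~\ref{lem:proper} there are only finitely many possibilities for $c$.

(iii) By (ii) the defect lies in a finite normal subgroup $N$ of $H$.
So $\kappa$ is a homomorphism modulo $N$.
The vectors $v_a\zeta$ with $\kappa(a)\in N$ lie in a compact set that does not contain $0$.
We apply $\theta^{-1}$ and conclude from Lemma~\ref{lem:proper} that the kernel is finite.
Let $g_1,\dots,g_r$ represent the left cosets of $G_0$ and put $\tilde\kappa(g_ia)=\kappa(a)$ for $a\in G_0$.
Then $\zeta\in E_{\tilde\kappa}$, and $\tilde\kappa$ takes values in the subgroup $\kappa(G_0)N$.
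This subgroup has finite index by Lemma~\ref{lem:index}.
\end{proof}

If $D$ is a torsion group, then Lemma~\ref{lem:sections} already proves Theorem~\ref{thm:main}(b).
In general a section might behave like the map $n\mapsto\lfloor\sqrt2\,n\rfloor$ on $\Z$, which is not within bounded distance of a homomorphism.
We rule this out by a winding number.

Let $B$ be a torsion-free abelian group.
Its dual $\widehat B$ is compact and connected.
By van Kampen's theorem \cite{vanKampen}, every continuous $f\colon\widehat B\to\T$ with $f(1)=1$ has a unique representation
\begin{equation}\label{eq:vankampen}
f(\chi)=\chi(b)^{-1}e^{i\phi(\chi)},
\end{equation}
where $b\in B$ and $\phi\colon\widehat B\to\R$ is continuous with $\phi(1)=0$.
By uniqueness $b$ and $\phi$ depend homomorphically on $f$.
If $\norm{f-f'}_\infty<1$, then $f/f'$ has a principal logarithm, so that $b=b'$ and $\norm{\phi-\phi'}_\infty\le\pi$.
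Hence on a precompact set of functions $b$ takes finitely many values and $\phi$ is bounded.

Let $\varphi\colon D\to B$ be a surjective homomorphism.
We use it to view the elements of $\widehat B$ as characters of $D$.
For $\chi\in\widehat B$ let $\Psi_\chi$ be the space of bounded functionals $\psi$ on $E$ with $\psi(\zeta d)=\chi(d)\psi(\zeta)$ for all $\zeta\in E$ and $d\in D$.
Put
\[
\Lambda_\varphi=\{(a,h)\in\Lambda:\varphi(hdh^{-1})=\varphi(d)\text{ for all }d\in D\}.
\]
This subgroup contains $\{e\}\times D$.
So it is the full preimage in $\Lambda$ of a subgroup $G_\varphi$ of $G$.

\begin{lemma}\label{lem:winding}
Each $\Psi_\chi$ is one-dimensional.
There is a homomorphism $w\colon\Lambda_\varphi\to B$ with the following properties.
\begin{itemize}
\item[(i)] We have $w(e,d)=\varphi(d)$ for all $d\in D$.
\item[(ii)] If $\kappa$ is a section on $G$, then $\{w(a,\kappa(a)):a\in G_\varphi\}$ is finite.
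\item[(iii)] We have $\psi(\sigma(\lambda)\zeta)=\chi(w(\lambda))^{-1}\psi(\zeta)$ for all $\lambda\in\Lambda_\varphi$, $\psi\in\Psi_\chi$ and $\zeta\in E$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $E=E_\kappa$.
Let $J$ be the set of all $j$ such that $\kappa_jh\sim\kappa$ for some $h$.
For $j\in J$ we replace $\xi_j$, $\eta_j$ and $\kappa_j$ by $\xi_jh$, $h^{-1}\eta_j$ and $\kappa_jh$.
So we may assume that $\kappa_j\sim\kappa$, and in particular $\xi_j\in E$.
By Lemmas~\ref{lem:decomposition}(i) and~\ref{lem:functionals}(i), every $\zeta\in E$ satisfies
\begin{equation}\label{eq:frame}
\zeta=\sum_{j\in J}\xi_j(\eta_j\zeta)\qquad\text{and}\qquad\eta_j\zeta\in\ell^1(D)\quad\text{for }j\in J.
\end{equation}

For $\chi\in\widehat B$ define $R_\chi\colon E\to\ell^1(J)$ by $(R_\chi\zeta)(j)=\chi(\eta_j\zeta)$.
Each coordinate of $R_\chi$ belongs to $\Psi_\chi$.
Conversely, \eqref{eq:frame} shows that every $\psi\in\Psi_\chi$ satisfies
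\[
\psi(\zeta)=\sum_{j\in J}\psi(\xi_j)\,(R_\chi\zeta)(j).
\]
So $\Psi_\chi$ consists of the bounded functionals that factor through $R_\chi$.

Let $P_\chi$ be the operator on $\ell^1(J)$ with matrix entries $\chi(\eta_i\xi_j)$.
Its $j$th column is $R_\chi\xi_j$.
So its range is contained in $R_\chi E$, and \eqref{eq:frame} gives $P_\chi R_\chi=R_\chi$.
Thus $P_\chi$ is an idempotent with range $R_\chi E$.
Its entries are bounded by the summable family $\norm{\eta_i}\norm{\xi_j}$.
Hence $P_\chi$ is compact and depends continuously on $\chi$ in norm.
So its rank is finite and locally constant, and it equals $\dim\Psi_\chi$.
By Lemma~\ref{lem:functionals}(ii) we have $\Psi_1=\C\,\varepsilon|_E$.
Since $\widehat B$ is connected, every $P_\chi$ has rank one.
In particular
\begin{equation}\label{eq:trace}
\sum_{j\in J}\chi(\eta_j\xi_j)=1.
\end{equation}

Let $\lambda=(a,h)\in\Lambda_\varphi$.
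Since $\sigma(\lambda)(\zeta d)=(\sigma(\lambda)\zeta)\,hdh^{-1}$, composition with $\sigma(\lambda)$ preserves $\Psi_\chi$.
It acts on this line by a scalar $\Delta_\lambda(\chi)$, which is multiplicative in $\lambda$.
The scalar has modulus $1$ because $\sigma$ is bounded.
We apply this to the coordinates of $R_\chi$ and use \eqref{eq:trace} to get
\[
\Delta_\lambda(\chi)=\sum_{j\in J}\chi\bigl(\eta_j\,\sigma(\lambda)\xi_j\bigr).
\]
The $j$th term has modulus at most $C\norm{\eta_j}\norm{\xi_j}$.
So $\Delta_\lambda$ is continuous on $\widehat B$.
We have $\Delta_\lambda(1)=1$ because $\varepsilon$ is invariant under $\sigma$.
By \eqref{eq:vankampen} we can write
\[
\Delta_\lambda(\chi)=\chi(w(\lambda))^{-1}e^{i\phi_\lambda(\chi)},
\]
and both $\lambda\mapsto w(\lambda)$ and $\lambda\mapsto\phi_\lambda$ are homomorphisms.

For $d\in D$ we have $\Delta_{(e,d)}(\chi)=\chi(d)^{-1}$.
This gives (i) and $\phi_{(e,d)}=0$.
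Now let $\kappa$ be a section on $G$ and put $\lambda_a=(a,\kappa(a))$ for $a\in G_\varphi$.
For each $j\in J$ the vectors $\sigma(\lambda_a)\xi_j$ form a precompact set.
By the formula for $\Delta_\lambda$, the functions $\Delta_{\lambda_a}$ form a precompact set as well.
This gives (ii) and shows that the $\phi_{\lambda_a}$ are uniformly bounded.
Every element of $\Lambda_\varphi$ has the form $(e,d)\lambda_a$.
So $\lambda\mapsto\phi_\lambda$ is a bounded homomorphism into a normed space, and it must vanish.
This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Let $\kappa$ be a section on $G$ and put $\lambda_a=(a,\kappa(a))$.
Let $D_0$ be the normal subgroup of $H$ generated by the defect of $\kappa$.
It is a finitely generated subgroup of $D$.
So its centralizer $H'$ has finite index in $H$.

Let $V=(D/T)\otimes\Q$ and let $V_0$ be the subspace spanned by the image of $D_0$.
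The group $H'$ acts on $V$ with finite orbits and fixes $V_0$ pointwise.
Choose a linear projection $p_0\colon V\to V_0$.
Let $p(x)$ be the average of $p_0$ over the $H'$-orbit of $x$.
Any two vectors are fixed by a common normal subgroup of finite index in $H'$, and we may average over the finite quotient.
So $p$ is linear.
It is $H'$-invariant and it is the identity on $V_0$.
Let $\varphi$ be the composition of $D\to V$ with $p$, and let $B=\varphi(D)$.
Then $D_0\cap\ker\varphi\subseteq T$.
The group $\Lambda_\varphi$ contains $\Lambda\cap(G\times H')$.
So $G_\varphi$ has finite index in $G$.

Let $w$ be given by Lemma~\ref{lem:winding}.
The defect of $\kappa$ lies in $D_0$.
So $a\mapsto w(\lambda_a)+\varphi(D_0)$ is a homomorphism from $G_\varphi$ to $B/\varphi(D_0)$.
Its image is finite.
So its kernel $G_0$ has finite index in $G$.
For $a\in G_0$ choose $d_a\in D_0$ with $\varphi(d_a)=-w(\lambda_a)$.
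Only finitely many elements $d_a$ are needed.
Then $\kappa'(a)=d_a\kappa(a)$ is a section on $G_0$ with $w(a,\kappa'(a))=0$ for all $a\in G_0$.
The defect of $\kappa'$ lies in $D_0$ because $D_0$ is normal.
It lies in $\ker\varphi$ because $w$ is a homomorphism.
So it lies in $T$, and Lemma~\ref{lem:sections}(iii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(c)}]
The hypothesis says that $D/T$ is central in $H/T$.
Let $\varphi$ be the quotient map from $D$ to $B=D/T$.
Then $\Lambda_\varphi=\Lambda$.
By Lemma~\ref{lem:winding} we can correct a section by finitely many elements of $D$, and obtain a section $\kappa$ on $G$ with $w(a,\kappa(a))=0$ for all $a$.
Its defect lies in $T$.
Lemma~\ref{lem:sections}(iii) gives a finite normal subgroup $N$ of $H$ and a homomorphism $G\to H/N$ with finite kernel.
Its image is $L/N$, where $L=\kappa(G)N$ has finite index in $H$.

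We claim that $H=LT$.
Since $\Lambda$ projects onto $H$ we have $H=LD$.
As $D/T$ is central in $H/T$, the subgroup $LT$ is normal and $H/LT$ is abelian.
Let $\chi$ be a character of $H$ that is trivial on $LT$.
Its restriction to $D$ lies in $\widehat B$.
The corresponding space $\Psi_\chi$ is nonzero, and by Lemma~\ref{lem:functionals}(ii) it is spanned by $\chi|_E$.
Choose $\zeta\in E$ with $\chi(\zeta)\neq0$.
By Lemma~\ref{lem:winding}(iii),
\[
\chi(v_a)\chi(\zeta)=\chi\bigl(v_a\zeta\kappa(a)^{-1}\bigr)=\chi(\zeta)\qquad\text{for all }a\in G.
\]
So $\chi\circ\theta=\varepsilon\circ\theta$, and $\chi$ is trivial.
This proves the claim.

Hence $L$ has a finite set of coset representatives in $T$.
We enlarge $N$ to a finite normal subgroup that contains them.
The homomorphism $G\to H/N$ is then surjective and its kernel is still finite.
\end{proof}

\section{Consequences}\label{sec:consequences}

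The hypothesis of Theorem~\ref{thm:main}(c) holds whenever $\FC(H)$ is a torsion group or is central.
If there is no torsion in $\FC(H)$, then the finite kernels disappear too.

\begin{corollary}\label{cor:determined}
Suppose that $\FC(H)$ is central and torsion-free.
Then every discrete group $G$ with $\ell^1(G)\cong\ell^1(H)$ is isomorphic to $H$.
This applies to ICC groups, to torsion-free nilpotent groups and to bi-orderable groups.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main}(c) gives $G/M\cong H/N$ with $M$ and $N$ finite.
The group $N$ is trivial because it lies in $\FC(H)$.
The center of $\ell^1(H)$ is $\ell^1(\FC(H))$.
Its only idempotents are $0$ and $1$, since the dual of $\FC(H)$ is connected.
The uniform probability measure on $M$ is a nonzero central idempotent of $\ell^1(G)$.
So it equals $1$ and $M$ is trivial.

Torsion-free nilpotent groups and bi-orderable groups have unique roots, that is, $x^n=y^n$ with $n\ge1$ implies $x=y$.
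Let $d\in\FC(H)$ and $h\in H$ for such a group.
Some positive power $h^n$ commutes with $d$.
Then $(dhd^{-1})^n=h^n$, and so $d$ commutes with $h$.
\end{proof}

Let $F_\infty(G)$ be the FC-hypercenter of $G$, the last term of its upper FC-central series.
Then $G/F_\infty(G)$ is the largest ICC quotient of $G$.
By \cite{Omland} it is trivial exactly when $\ell^1(G)$ is hermitian.
We can now say that the algebra determines this quotient completely, even without its involution.

\begin{corollary}\label{cor:hypercenter}
If $\ell^1(G)$ and $\ell^1(H)$ are isomorphic as complex algebras, then $G/F_\infty(G)\cong H/F_\infty(H)$.
\end{corollary}

\begin{proof}
The FC-hypercenter of $G/\FC(G)$ is $F_\infty(G)/\FC(G)$, and the same holds for $H$.
So the assertion follows from Theorem~\ref{thm:main}(a).
\end{proof}

\begin{remark}
We do not know whether the passage to subgroups of finite index in Theorem~\ref{thm:main}(b) is ever necessary.
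By (c) this can only happen when $H$ acts nontrivially on $\FC(H)$ modulo torsion.
In particular we leave open whether every torsion-free group is determined by its $\ell^1$-algebra.
Our argument also does not cover nondiscrete locally compact groups.
\end{remark}

\end{document}
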